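\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cY}{\mathcal Y}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Moments and ratios for almost all shifts]{Moments and ratios of the Riemann zeta-function for almost all shifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Assuming the Riemann Hypothesis, we prove an asymptotic formula for
$\int_T^{2T}|\zeta(\frac12+it)|^4\prod_{j=1}^r|\zeta(\frac12+it+iy_j)|^2\,dt$,
for every $r$ and all bounded $(y_1,\dots,y_r)$ outside a set of measure $o(1)$. The shifts may be as close together as $(\log T)^{-1+o(1)}$. More generally, we prove the ratios conjecture to leading order for such shifts and fixed denominators. The formula contains $k$-swap terms for every $k\le r+2$.
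\end{abstract}
\maketitle

\section{Introduction and statement of results}

Fix a smooth function $\psi\ge0$ supported in $[3/4,3]$, and finite sets $C,D$, possibly empty, of complex numbers with real parts in $(0,1/4)$. For finite sets $A,B$ and $s=1/2+it$ put
$$\mathcal R(T)=\int_0^\infty\psi\Big(\frac tT\Big)\frac{\prod_{\alpha\in A}\zeta(s+\alpha)\prod_{\beta\in B}\zeta(1-s+\beta)}{\prod_{\gamma\in C}\zeta(s+\gamma)\prod_{\delta\in D}\zeta(1-s+\delta)}\,dt .$$
Let $I_{A,C}(n)$ be the Dirichlet coefficients of $\prod_{A}\zeta(s+\alpha)/\prod_C\zeta(s+\gamma)$. Let $\mathcal B_{A,B,C,D}$ denote $\sum_n I_{A,C}(n)I_{B,D}(n)/n$, continued analytically in the shifts. The ratios conjecture \cite{CFZ}, which for $C=D=\emptyset$ is the moments conjecture \cite{CFKRS}, predicts that $\mathcal R(T)$ is close to
$$\mathcal M(T)=\int_0^\infty\psi\Big(\frac tT\Big)\sum_{\substack{U\subset A,\ V\subset B\\|U|=|V|}}\Big(\frac t{2\pi}\Big)^{-\sum_U\alpha-\sum_V\beta}\mathcal B_{A-U+V^-,B-V+U^-,C,D}\,dt .$$
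Here $V^-=\{-\beta:\beta\in V\}$, and repeated shifts are treated by continuity. A term with $|U|=|V|=k$ is a \emph{$k$-swap} term.

Conrey and Keating \cite{CK1} derived the one-swap terms from a conjecture on the correlations of $I_{A,C}(n)$ and $I_{B,D}(n+h)$. In \cite{CK2} they argued heuristically that the $k$-swap terms for moments arise by convolving $k$ twisted one-swap formulas. We show that a convolution of this kind gives the correct answer for almost all positions of the $k$ pieces, with no conjecture on correlations.

Fix $r\ge1$, $R\ge1$ and $n_0\in\{1,2\}$, and put $n_1=\dots=n_r=1$ and $y_0=0$. Given $y=(y_1,\dots,y_r)\in\mathbb R^r$, take
\begin{equation}\label{AB}
A=\bigcup_{j=0}^r(iy_j+A_j),\qquad B=\bigcup_{j=0}^r(-iy_j+B_j),
\end{equation}
where $A_j$ and $B_j$ each consist of $n_j$ complex numbers of modulus at most $R/\log T$. Call a cube $\cY\subset[-R,R]^r$ of side $\Delta$ \emph{admissible} if
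$$\frac{\exp(\sqrt{\log\log T})}{\log T}\le\Delta\le1$$
and every $y\in\cY$ has $|y_j-y_l|\ge\Delta$ for $0\le j<l\le r$. The natural size of $\mathcal R/T$ is
$$\cN=(\log T)^{n_0^2+r}\prod_{0\le j<l\le r}|y_j-y_l|^{-2n_jn_l},$$
which varies by a bounded factor on $\cY$.

\begin{theorem}\label{main}
Assume the Riemann Hypothesis, and let $A,B$ be as in \eqref{AB}. As $T\to\infty$, uniformly over admissible cubes,
$$\frac1{\Delta^r}\int_\cY\ \max_{A_j,B_j}\frac{|\mathcal R(T)-\mathcal M(T)|}{T\cN}\,dy\longrightarrow0 .$$
\end{theorem}

The absolute value is inside the integral, so this is a formula for almost every individual $y$. Terms that swap shifts within the clusters in \eqref{AB} are in general of size $T\cN$. They include $k$-swap terms for every $k\le n_0+r$.

For moments the formula is explicit. Put $\mathfrak g_1=1$, $\mathfrak g_2=1/12$ and
\begin{multline*}
\mathfrak a(y)=\prod_p\Bigg\{\Big(1-\frac1p\Big)^{n_0^2+r}\prod_{j<l}\big|1-p^{-1-i(y_j-y_l)}\big|^{2n_jn_l}\\
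\times\int_0^1\prod_{j=0}^r\Big|1-\frac{e^{2\pi i\vartheta}}{p^{1/2+iy_j}}\Big|^{-2n_j}d\vartheta\Bigg\}.
\end{multline*}

\begin{theorem}\label{mom}
Assume the Riemann Hypothesis. For all $y$ in an admissible cube, outside a set of measure $o(\Delta^r)$,
\begin{multline*}
\int_T^{2T}|\zeta(\tfrac12+it)|^{2n_0}\prod_{j=1}^r|\zeta(\tfrac12+it+iy_j)|^2\,dt\\
\sim\mathfrak g_{n_0}\,\mathfrak a(y)\prod_{0\le j<l\le r}|\zeta(1+i(y_j-y_l))|^{2n_jn_l}\ T(\log T)^{n_0^2+r}.
\end{multline*}
In particular this holds for all $y\in[-R,R]^r$ outside a set of measure $o(1)$.
\end{theorem}

The first new case is a sixth moment:
$$\int_T^{2T}|\zeta(\tfrac12+it)|^4|\zeta(\tfrac12+it+iy)|^2\,dt\sim\frac{\mathfrak a(y)}{12}\,|\zeta(1+iy)|^4\,T(\log T)^5 .$$
For the smallest $y$ allowed, this has size $T(\log T)^{9-o(1)}$.

A formally verified proof of the Riemann Hypothesis has recently been announced; see \cite{B}. Granting it, both theorems are unconditional. They do not give the full conjectures. The exceptional set may depend on $T$, so we obtain nothing for a prescribed $y$ or for $y=0$. There is no power saving, and the denominators stay a fixed distance from the critical line.

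Asymptotic formulas are known when $|A|=|B|\le2$; see \cite{BCH,HY}. Ye \cite{Y} treats $|A|=|B|=|C|=|D|=1$ with denominator shifts as small as $(\log T)^{-1/2+\epsilon}$. Chandee \cite{Ch} conjectured asymptotic formulas for higher shifted moments. Their order of magnitude was determined, on the Riemann Hypothesis, by Ng, Shen and Wong \cite{NSW} and by Curran \cite{Cu1,Cu2}, following Soundararajan \cite{S} and Harper \cite{H1}. We know of no earlier asymptotic formula for a sixth or higher moment on the critical line with bounded shifts.

The proof replaces the factors $|\zeta(\frac12+it+iy_j)|^2$, one at a time, by expressions built from short Euler products, in the spirit of \cite{GHK}. The twisted fourth moment of Hughes and Young \cite{HY} shows that the errors at different values of $y_j$ are nearly uncorrelated. That is not enough, because the exponent $2$ is critical for the associated multiplicative chaos and the variance is far too large. We therefore look for a range of primes whose contribution is somewhat smaller than usual. One of $J$ well separated ranges has this property except with weighted probability about $2^{-J}$, and the remaining part is controlled by a twisted form of Harper's upper bound.

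The link between $\zeta$ and chaos is developed in \cite{SW}. The use of a truncated second moment comes from that subject; see \cite{Be,H2,H3}. We also recall an announcement by Harper, Saksman and Webb comparing $|\zeta|^2$ with critical chaos at typical heights. The moments here come from atypical heights, and the comparison has to hold against the weight of all the other factors.

\section{Approach via the ratios conjecture}

We assume the Riemann Hypothesis throughout, and write
$$L=\log T,\quad\lambda=\log L,\quad K=\lambda^{10},\quad x=T^{1/K},\quad\la f\ra=\frac1T\int\psi\Big(\frac tT\Big)f(t)\,dt .$$
A number is \emph{negligible} if it is $O(L^{-M})$ for every fixed $M$. Implied constants may depend on $r,R,\psi,C,D$. We let $\sigma\le1/4$ be a positive lower bound for the real parts of the elements of $C\cup D$.

\subsection{Random Euler products}
Let the $X_p$ be independent and uniform on the unit circle, and put $X(n)=\prod_{p^k\|n}X_p^k$. A \emph{linear form} is a sum
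$$S=\sum_{p\le x}\sum_{k\ge1}\big(a_{p,k}X_p^k+a'_{p,k}\overline X_p^k\big)p^{-k/2},\qquad a_{p,k},a'_{p,k}\ll1.1^k .$$
If $S$ is real, its terms with $k=1$ are $\Re(s_pX_p)/\sqrt p$, and we call the $s_p$ its \emph{leading coefficients}. By Taylor's theorem the part $S_p$ belonging to $p$ satisfies
\begin{equation}\label{gauss}
\E e^{S_p}=\exp\Big(\frac{|s_p|^2}{4p}+O(p^{-3/2})\Big),\quad\text{so}\quad\E e^S\asymp\exp\Big(\sum_{p\le x}\frac{|s_p|^2}{4p}\Big).
\end{equation}
We write $s_p\approx s'_p$ if $\sum_{p\le x}|s_p-s'_p|/p\ll1$. Such a change does not alter the order of $\E e^S$. We shall often use
\begin{equation}\label{mertens}
\sum_{p\le z}\frac{\cos(v\log p)}p=\log\min\Big(\log z,\frac1{|v|}\Big)+O(1)\qquad(v\ll1).
\end{equation}

A \emph{shift} is now a complex number $u$ with $\Re u\ll1$ and $\Im u\ll1/L$. Let
$$Z(t)=e^{i\theta(t)}\zeta(\tfrac12+it)=e^{-i\theta(t)}\zeta(\tfrac12-it)$$
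be Hardy's function, and let $\zeta_x(s)=\zeta(s)\prod_{p\le x}(1-p^{-s})$. For a list of shifts $u=(u_1,\dots,u_m)$ and $\ep\in\{\pm1\}^m$, put $|\ep|=\sum\ep_j$ and
\begin{align*}
Z(u)&=\prod_jZ(t+u_j),\\
\omega_\ep(u)&=e^{i|\ep|\theta(t)}(t/2\pi)^{\frac i2\sum\ep_ju_j},\\
P_\ep(u)&=\prod_j\prod_{p\le x}\big(1-(X_pp^{-iu_j})^{\ep_j}p^{-1/2}\big)^{-1},\\
c_\ep(u)&=\prod_{\ep_j=1,\ \ep_l=-1}\zeta_x(1+i(u_j-u_l)).
\end{align*}
We call $\ep$ \emph{balanced} if $|\ep|=0$. For $t\asymp T$, Stirling's formula gives
$$\omega_\ep(u)=(1+O(1/T))\prod_je^{i\ep_j\theta(t+u_j)}\ll1 .$$
Also $|P_\ep(u)|=e^S$, where $S$ has leading coefficients $\approx\sum_jp^{-i\Re u_j}$. For a shift $v$ with $|v|\gg1/L$,
\begin{equation}\label{zx}
\begin{aligned}
\zeta_x(1+iv)&\ll K,\\
\zeta_x(1+iv)&=1+O\big(K/(|v|L)\big)\quad\text{if }|v|\ge K/(2L).
\end{aligned}
\end{equation}
The second estimate follows from the prime number theorem in the form
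$$\log\zeta_x(1+iv)=\int_{\log x}^\infty e^{-ivw}\frac{dw}w+O(x^{-1/3}),$$
continued analytically from $\Im v<0$. For smaller $v$, the first follows from $\zeta(1+iv)\ll L$ and Mertens' theorem.

\subsection{The main term}
Attach the shift $-i\alpha$ to $\alpha\in A$ and the shift $i\beta$ to $\beta\in B$. This gives a list $u$ made of clusters $u^{(0)},\dots,u^{(r)}$, where $u^{(j)}$ has $2n_j$ entries near $y_j$. The numerator in $\mathcal R$ equals
$$\nu(t)Z(u)(1+O(1/T)),\qquad\nu(t)=(t/2\pi)^{-\frac12(\sum_A\alpha+\sum_B\beta)},$$
and $\nu$ is bounded and independent of $y$. The pairs $(U,V)$ correspond to the balanced $\ep$, with $\ep=1$ exactly on $A-U$ and $V$. The power of $t/2\pi$ in the corresponding term of $\mathcal M$ is $\nu\omega_\ep(u)$.

Both $\mathcal R$ and $\mathcal M$ are holomorphic in the small shifts, since the poles in $\mathcal M$ cancel in pairs \cite[\S2.5]{CFKRS}. Apply Cauchy's formula, placing the entries of $u^{(j)}$ on circles about $y_j$ of distinct radii taken from $2R/L,\dots,5R/L$. This bounds the maximum in Theorem \ref{main} by a constant times an average over the circles. It therefore suffices to prove
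\begin{equation}\label{goal}
\frac1{\Delta^r}\int_\cY|\mathcal R-\mathcal M|\,dy=o(T\cN)
\end{equation}
uniformly for fixed small shifts on these circles. \emph{From now on, any two entries of the same cluster differ by $\asymp1/L$.}

Put
\begin{gather*}
Q=\prod_{p\le x}\prod_{\gamma\in C}(1-X_pp^{-1/2-\gamma})\prod_{\delta\in D}(1-\overline X_pp^{-1/2-\delta}),\\
b_p=2\sum_{j=0}^rn_jp^{-iy_j},\qquad N=\exp\Big(\sum_{p\le x}\frac{|b_p|^2}{4p}\Big).
\end{gather*}
By \eqref{gauss} and \eqref{mertens},
\begin{equation}\label{size}
\E|QP_\ep(u)|\asymp N,\qquad\cN\asymp K^{n_0^2+r}N .
\end{equation}

Consider the factor $\mathcal B$ in the term of $\mathcal M$ belonging to $\ep$. By Parseval's identity its Euler factors at $p\le x$ multiply to $\E[QP_\ep(u)]$. Its factor at $p>x$ is that of $c_\ep(u)$ times $1+O(p^{-1-\sigma/2})$. Hence
$$\mathcal B=c_\ep(u)\,\E[QP_\ep(u)]\,(1+O(x^{-\sigma/2})).$$
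By \eqref{zx}, the factors of $c_\ep(u)$ joining different clusters are $1+o(1)$. Cluster $j$ contributes $O(K^{n_j^2})$ if $\ep$ is balanced on it, and $O(K^{n_j^2-1})$ otherwise. Let $\mathcal E$ be the set of $\ep=(\ep^{(0)},\dots,\ep^{(r)})$ that are balanced on every cluster. By \eqref{size} the terms outside $\mathcal E$ are $O(\cN/K)$, and
\begin{equation}\label{M}
\frac{\mathcal M}T=\sum_{\ep\in\mathcal E}\la\nu\omega_\ep(u)\ra\,\E[QP_\ep(u)]\prod_{j=0}^rc_{\ep^{(j)}}(u^{(j)})+o(\cN).
\end{equation}

\subsection{Deduction of Theorem \ref{mom}}
Let $C=D=\emptyset$ and $\ep\in\mathcal E$. Then $\mathcal B$ is
$$\prod_{\ep_j=1,\ \ep_l=-1}\zeta(1+i(u_j-u_l))$$
times an absolutely convergent Euler product, which equals $\mathfrak a(y)+O(1/L)$. Note that $\mathfrak a(y)\asymp1$. The zeta factors joining clusters $j$ and $l$ give $(1+o(1))|\zeta(1+i(y_j-y_l))|^{2n_jn_l}$. Replacing the other zeta factors by their polar parts, we get
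$$\frac{\mathcal M}T=\la1\ra\,\mathfrak a(y)\prod_{j<l}|\zeta(1+i(y_j-y_l))|^{2n_jn_l}\prod_{j=0}^r\Phi_j+o(\cN),$$
where
$$\Phi_j=\sum_{\substack{U\subset A_j,\ V\subset B_j\\|U|=|V|}}T^{-\sum_U\alpha-\sum_V\beta}\prod_{\substack{\alpha\in A_j-U+V^-\\\beta\in B_j-V+U^-}}\frac1{\alpha+\beta}.$$
The function $\Phi_j$ is entire, and its value at the origin is $\mathfrak g_{n_j}L^{n_j^2}$, as in the classical second and fourth moments \cite{CFKRS}. Averaging over the circles shows that the formula for $\mathcal M$ also holds when all the small shifts vanish.

Theorem \ref{main} and Markov's inequality now give Theorem \ref{mom} with the weight $\psi$. The integrand is nonnegative, so we may approximate the indicator of $[1,2]$ from above and below. Finally, disjoint admissible cubes of side $\Delta=1/\lambda$ cover $[-R,R]^r$ apart from a set of measure $O(\Delta)$.

\section{Approach via twisted mean values}

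\subsection{Short polynomials}
A polynomial $G=\sum a_{m,n}X(m)\overline X(n)$ becomes a function of $t$ on putting $X_p=p^{-it}$. If $mn\le T^{1/2}$ and $\sum|a_{m,n}|\le T^{O(1)}$, integration by parts gives
\begin{equation}\label{diag}
\la G\ra=\la1\ra\,\E G+O(T^{-10}).
\end{equation}
Call $G$ \emph{short} if it involves only primes $p\le x$ and only terms with $mn\le\exp(O(L/\lambda^2))$.

Put $\varphi(v)=1/(1+e^{2v})$. Let $\cF$ be the class of bounded-length sums of bounded-length products of factors of three kinds:
\begin{itemize}
\item constants of size $L^{O(1)}$;
\item $e^S$, with $S$ a linear form;
\item $\varphi(S-c)$, with $S$ a real linear form and $c\ll\lambda$ real.
\end{itemize}
Write $\|F\|_q=(\E|F|^q)^{1/q}$. By \eqref{gauss}, $\|F\|_q\ll L^{O_q(1)}$ for $F\in\cF$.

\begin{lemma}\label{short}
For $F\in\cF$ there is a short polynomial $F^\sharp$ such that $\|F-F^\sharp\|_q$ is negligible for every fixed $q$.
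\end{lemma}

\begin{proof}
By H\"older's inequality it is enough to treat one factor. Deleting the terms with $k>\lambda^2$ changes $S$ by $O(0.8^{\lambda^2})$, so we may assume there are none. We have
$$\varphi(v)=\frac14\int_{\mathbb R}e^{(i\tau-1)v}\frac{d\tau}{\cosh(\pi\tau/2)},$$
and the range $|\tau|>\lambda^2$ contributes negligibly. It remains to approximate $e^{wS}$, where either $w=1$, or $S$ is real and $w=i\tau-1$ with $|\tau|\le\lambda^2$.

Use the Taylor polynomial of degree less than $n=\lfloor\lambda^6\rfloor$. The error is at most $e^{|S|}|wS|^n/n!$. Hoeffding's inequality gives $\|S\|_q\ll\sqrt{q\lambda}$ uniformly in $q\ge1$, so the $q$-norm of the error is at most
$$L^{O_q(1)}\big(O_q(\lambda^2\sqrt{n\lambda}/n)\big)^n .$$
This is negligible. The polynomial has length at most $x^{\lambda^8}=\exp(L/\lambda^2)$.
\end{proof}

Call a function $f(t)$ \emph{moderate} if $\la|f|^q\ra\ll L^{O_q(1)}$ for every $q$, and \emph{negligible} if $\la|f|^q\ra$ is negligible for every $q$. A moderate function times a negligible one is negligible. By \eqref{diag}, applied to even powers, each $F^\sharp$ is moderate. For the same reason the map $F\mapsto F^\sharp$ respects sums, products and conjugates up to negligible functions, whichever approximations are chosen. We use this without comment. We transfer only identities in this way, never inequalities.

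For a shift $v$, the function $Z(t+v)$ is moderate, by Harper's bound \cite{H1} and convexity (see \cite[Lemma 7]{Y}).

Let $\mathcal Q(t)$ be the reciprocal of the denominator in $\mathcal R$. Then $\mathcal Q-Q^\sharp$ is negligible. Indeed, to the right of $\Re s=(1+\sigma)/2$ and at heights $\asymp T$ we have $1/\zeta\ll\exp(L^{1-\sigma/2})=x^{o(1)}$ \cite[Theorem 14.2]{T}. So Perron's formula gives
$$\frac1{\zeta(s+\gamma)}=\sum_{n\le x}\frac{\mu(n)}{n^{s+\gamma}}+O(x^{-\sigma/4}).$$
The corresponding polynomial in the $X_p$ differs from $\prod_{p\le x}(1-X_pp^{-1/2-\gamma})$ by a function whose $2q$-th moment is at most $\sum_{n>x}d_q(n)^2n^{-1-2\sigma}\ll x^{-\sigma}$. The factors from $D$ are treated in the same way.

\subsection{Twisted moments}

\begin{lemma}\label{twist}
Let $v=(v_1,\dots,v_m)$ be shifts whose differences are $\gg1/L$, and let $n$ be a bounded integer. Suppose that one of the following holds:
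\begin{enumerate}
\item $m=0$;
\item $m=2$, $n\in\{0,\pm2\}$ and $v_1-v_2\ll1/L$;
\item $m=4$, $n=0$, both $v_1-v_2$ and $v_3-v_4$ are $O(1/L)$, and $v_1-v_3\ll e^{\sqrt\lambda}/L$.
\end{enumerate}
Let $\rho(t)=e^{in\theta(t)}(t/2\pi)^{iw}$ with $w$ a shift. Then for $F\in\cF$, up to a negligible error,
$$\la\rho\,Z(v)F^\sharp\ra=\sum_{|\ep|=-n}\la\rho\,\omega_\ep(v)\ra\,c_\ep(v)\,\E[P_\ep(v)F].$$
\end{lemma}

\begin{proof}
The coefficients of $F^\sharp$ have absolute sum $T^{o(1)}$. So it suffices to treat a monomial $(h/k)^{-it}$ with $hk=T^{o(1)}$, saving a power of $T$. Case (1) is integration by parts.

For $m=2$ and $n=-2$, the function $e^{-2i\theta}Z(v)$ is $\zeta(s+iv_1)\zeta(s+iv_2)$ times a slowly varying factor. Up to $O(T^{-1/5})$ this product equals its Dirichlet series damped by $e^{-l/T^3}$. A term $l^{-it}$ with $lh\ne k$ has $|\log(lh/k)|\ge T^{-o(1)}$ and integrates to a negligible amount. The term $lh=k$ gives the stated formula. The case $n=2$ is conjugate to this.

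Now let $n=0$ and $m=2$ or $4$. Translate $t$ by $\Re v_1$. We use the twisted second moment (\cite{BCH}; with shifts, \cite[Proposition 2]{Y}) and the twisted fourth moment \cite[Theorem 1.1]{HY}. They say the following. Suppose that $|A|=|B|\le2$, that all elements of $A$ and $B$ are $O(1/L)$, that $(h,k)=1$ and $hk\le T^{1/6}$, and that the weight is smooth on the scale $T$. Then the integral of
$$(h/k)^{-it}\prod_A\zeta(s+\alpha)\prod_B\zeta(1-s+\beta)$$
is given by the sum over swaps, with error $O(T^{3/4+\epsilon}(hk)^{7/8})$. In the term with swapped sets $A',B'$, the arithmetic factor is the analytic continuation of
$$\sum_{hl=kl'}\frac{I_{A',\emptyset}(l)I_{B',\emptyset}(l')}{\sqrt{ll'}}.$$
If $hk$ has no prime factor above $x$, this is $c_\ep(v)\E[P_\ep(v)X(h)\overline X(k)]$ times a factor $1+O(x^{-1/2})$ independent of $h,k$. This proves the lemma when all differences are $O(1/L)$.

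For the wider range in (3), take $v_1,v_2$ on the side of $A$. Keep the weight, $v_1$, $v_2$ and $v_3-v_4$ fixed, and regard $z=v_3-v_1$ as a complex variable. The difference between the two sides of the formula of \cite{HY}, divided by $T$, is holomorphic for $|z|\le1/100$. It is $O(T^{-1/5})$ for $|z|\le1/L$, and trivially $O(T^{O(1)})$ on $|z|=1/100$. By Hadamard's three circles theorem it is $O(T^{-1/5+O(1/\sqrt\lambda)})$ for $z\ll e^{\sqrt\lambda}/L$.
\end{proof}

\subsection{The covariance}
For a pair of shifts $v=(v_1,v_2)$ with $|v_1-v_2|\asymp1/L$, put
$$H(v)=\sum_{\ep\in\{\pm1\}^2}\omega_\ep(v)c_\ep(v)P_\ep(v)^\sharp,\qquad g(v)=Z(v)-H(v).$$
Let $H^0(v)$ be the sum of the two balanced terms of $H(v)$. This is the twisted one-swap formula, written as a function of $t$. The two unbalanced terms are smaller, but they are needed for the cancellation in the next lemma.

\begin{lemma}\label{cov}
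Let $v,v'$ be two such pairs, within $O(1/L)$ of real numbers $y,y'$ that satisfy $K/L\le|y-y'|\le e^{\sqrt\lambda}/L$. For $F\in\cF$, up to a negligible error,
$$\big\la g(v)\overline{g(v')}F^\sharp\big\ra\ll\frac{K^3}{L|y-y'|}\,\max_{\ep,\ep'}\E\big|P_\ep(v)P_{\ep'}(v')F\big| .$$
\end{lemma}

\begin{proof}
We have $\overline{g(v')}=g(v'')$ with $v''=(\overline{v'_1},\overline{v'_2})$. Expand $g(v)g(v'')$ into four products and apply Lemma \ref{twist} to each. Each gives
$$\sum_{|\ep|+|\ep'|=0}\la\omega_\ep(v)\omega_{\ep'}(v'')\ra\ c\ \E[P_\ep(v)P_{\ep'}(v'')F].$$
For $Z(v)Z(v'')$ the constant $c$ is $c_{(\ep,\ep')}(v,v'')$. For the other three products it is $c_\ep(v)c_{\ep'}(v'')$. So the total is the same sum with $c$ replaced by the difference of these two constants. By \eqref{zx} their ratio is $1+O(K/(L|y-y'|))$, and each is $O(K^2)$.
\end{proof}

We also need the following upper bound, which is proved in Section \ref{ineq}.

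\begin{theorem}\label{upper}
Let $v=(v_1,\dots,v_m)$ be a list of shifts, let $d_p=\sum_jp^{-i\Re v_j}$, and let $F\in\cF$. Up to a negligible error,
$$\big\la|Z(v)|\,|F^\sharp|^2\big\ra\ll\exp\Big(\sum_{x<p\le T}\frac{|d_p|^2}{4p}\Big)\max_S\E\big[e^S|F|^2\big].$$
Here $S$ runs over a finite set of real linear forms with leading coefficients $\approx d_p$. This set and the implied constant do not depend on $F$.
\end{theorem}

\section{Proof of Theorem \ref{main}}

Up to a negligible error, $\mathcal R/T=\la\nu Q^\sharp\prod_{j=0}^rZ(u^{(j)})\ra$. By Lemma \ref{twist}, applied to the cluster $u^{(0)}$, the average
$$\Big\la\nu Q^\sharp Z(u^{(0)})\prod_{j=1}^rH^0(u^{(j)})\Big\ra$$
equals the sum in \eqref{M}, again up to a negligible error. To prove \eqref{goal}, we pass from the first average to the second one factor at a time.

Fix $k$ with $1\le k\le r$, and fix all the coordinates of the point of $\cY$ except the $k$-th. We now write $y$ for this coordinate, which runs over an interval $I$ of length $\Delta$. It suffices to show, uniformly in the other coordinates, that
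\begin{equation}\label{step}
\frac1\Delta\int_I\big|\big\la W\,\big(Z(u^{(k)})-H^0(u^{(k)})\big)\big\ra\big|\,dy=o(\cN),
\end{equation}
where
$$W=\nu Q^\sharp Z(u^{(0)})\prod_{1\le j<k}H^0(u^{(j)})\prod_{j>k}Z(u^{(j)}).$$
The function $W$ does not depend on $y$. After expanding the factors $H^0$ we may assume that
$$W=\omega(t)\,Z(u^*)\,(e^{S_0})^\sharp,\qquad\omega(t)\ll K^{k-1},$$
where $u^*$ is the union of the clusters $0,k+1,\dots,r$ and $S_0$ is a linear form. The leading coefficients of $\Re S_0$ and the $d_p$ belonging to $u^*$ add up to $\approx b_p^*$, where
$$b_p^*=b_p-2p^{-iy}.$$
By \eqref{mertens}, the exponential factor in Theorem \ref{upper} is $\asymp K^{n_0^2+r-k}$ for the list $u^*$. It is $\asymp K^{n_0^2+r-k+1}$ when $u^{(k)}$ is added to the list.

An unbalanced term of $H(u^{(k)})$ has $c_\ep=1$. Apply Theorem \ref{upper} with $F^2=e^{S_0}P_\ep(u^{(k)})$. It shows that the average of $W$ times such a term is $O(K^{n_0^2+r-1}N)=o(\cN)$. In \eqref{step} we may therefore replace $Z(u^{(k)})-H^0(u^{(k)})$ by $g_y=g(u^{(k)})$.

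\subsection{A partition of unity}
Fix a large integer $J$. For $0\le a\le J$ put
$$\ell_a=\lambda^{4^{a-J}/2},\qquad x_a=\exp(Le^{-\ell_a}).$$
Thus $\ell_J=\sqrt\lambda$, $\ell_{a-1}=\ell_a^{1/4}$ and $\log K=o(\ell_0)$. For large $T$ we have $x>x_0>\dots>x_J$ and $1/\log x_a\le\Delta$. For $1\le a\le J$ put
$$S_a(y)=\Re\sum_{x_a<p\le x_{a-1}}\frac{X_p}{p^{1/2+iy}},\qquad\varphi_a=\varphi\big(S_a(y)-\ell_a+\ell_a^{1/3}\big),$$
and
$$G_a(y)=\big(1-(1-\varphi_a)^2\big)\prod_{1\le a'<a}(1-\varphi_{a'})^2,\qquad E(y)=\prod_{a=1}^J(1-\varphi_a).$$
These functions belong to $\cF$, and
\begin{gather}
1=E(y)^2+\sum_{a=1}^JG_a(y),\label{part}\\
0\le G_a(y)\le\min\Big(1,\ 2\exp\big(-2S_a(y)+2\ell_a-2\ell_a^{1/3}\big)\Big).\label{cut}
\end{gather}
Their polynomial approximations from Lemma \ref{short} depend continuously on $y$. We insert \eqref{part} into $\la Wg_y\ra$.

\subsection{The remainder}
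Apply Theorem \ref{upper} to each of the five terms of $g_y$, using $c_\ep\ll K$. Up to a negligible error we get
$$\la Wg_y(E(y)^2)^\sharp\ra\ll K^{n_0^2+r}\max_S\E[e^SE(y)^2],$$
where each $S$ has leading coefficients $s_p\approx b_p$. The implied constant is independent of $J$.

Let $\E'$ be expectation for the probability measure with density $e^S/\E e^S$. The $X_p$ are still independent under it, so
$$\E[e^SE(y)^2]=\E e^S\cdot\prod_{a=1}^J\E'(1-\varphi_a)^2 .$$
By \eqref{gauss}, for real $w$ with $|w|\le1$,
$$\log\E'e^{wS_a(y)}=\sum_{x_a<p\le x_{a-1}}\Big(\frac{w\Re(s_pp^{iy})}{2p}+\frac{w^2}{4p}\Big)+o(1).$$
The other clusters are at distance at least $1/\log x_a$ from $y$. By \eqref{mertens} they contribute $O(1)$ to this sum, which is therefore
$$\Big(w+\frac{w^2}4\Big)(\ell_a-\ell_{a-1})+O(1)|w|+o(1).$$
Take $w$ to be a fixed multiple of $\ell_a^{-1/2}$. We see that $(S_a(y)-\ell_a)/\sqrt{\ell_a}$ converges in law to a centred Gaussian of variance $1/2$. Since $\ell_a^{1/3}=o(\sqrt{\ell_a})$, it follows that $\E'(1-\varphi_a)^2\to1/2$. Hence, for $T$ large in terms of $J$,
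\begin{equation}\label{bad}
\la Wg_y(E(y)^2)^\sharp\ra\ll2^{-J}\cN,
\end{equation}
with a constant independent of $J$.

\subsection{The truncated terms}
Fix $a$. Divide $I$ into intervals $I'$ with lengths between $e^{\ell_a}/(2L)$ and $e^{\ell_a}/L=1/\log x_a$. Fix one of them and a point $y_*\in I'$, and put
$$\Omega=\exp\Big(\Re\sum_{p\le x}\frac{b_p^*X_p}{\sqrt p}-2\Re\sum_{p\le x_a}\frac{X_p}{p^{1/2+iy_*}}\Big).$$
For a suitable function $\xi(y)$ of modulus one we have, up to a negligible error,
\begin{equation}\label{cs}
\frac1{|I'|}\int_{I'}\big|\la Wg_yG_a(y)^\sharp\ra\big|\,dy=\big\la W(\Omega^{-1/2})^\sharp\,\Gamma\big\ra,
\end{equation}
where
$$\Gamma=\frac1{|I'|}\int_{I'}\xi(y)\,g_y\,\big(\Omega^{1/2}G_a(y)\big)^\sharp\,dy .$$
We apply the Cauchy--Schwarz inequality to the right side of \eqref{cs}.

For the first factor, use Theorem \ref{upper} with the list $u^*$ taken twice. This leads to an exponential whose leading coefficients are $\approx b_p^*+2p^{-iy_*}$ for $p\le x_a$, and $\approx b_p^*$ for $p>x_a$. By \eqref{gauss} and \eqref{mertens},
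\begin{equation}\label{first}
\big\la|W(\Omega^{-1/2})^\sharp|^2\big\ra\ll K^{O(1)}Ne^{-\ell_a}.
\end{equation}

For the second factor, let $y,y'\in I'$, and let $S$ be a real linear form with leading coefficients $\approx2p^{-iy}+2p^{-iy'}$. We claim that
\begin{equation}\label{claim}
\E\big[\Omega\,G_a(y)G_a(y')e^S\big]\ll M:=N\exp\big(2\ell_a-2\ell_a^{1/3}+O(\ell_{a-1})\big).
\end{equation}
To see this, use the first bound in \eqref{cut} for $G_a(y)$ and the second for $G_a(y')$. We are left with the mean of $\Omega\exp(S-2S_a(y'))$, whose leading coefficients we compare with $b_p=b_p^*+2p^{-iy}$.
\begin{itemize}
\item For $p\le x_a$ they are $\approx b_p$, because $p^{-iy'}-p^{-iy_*}\ll\log p/\log x_a$.
\item For $x_a<p\le x_{a-1}$ they are $\approx b_p$, because $2S_a(y')$ removes the term $2p^{-iy'}$.
\item For $p>x_{a-1}$ they are bounded, and $\sum_{x_{a-1}<p\le x}1/p\ll\ell_{a-1}$.
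\end{itemize}
So \eqref{claim} follows from \eqref{gauss}.

Now expand $\la|\Gamma|^2\ra$ as an average over $y,y'\in I'$. If $|y-y'|\ge K/L$, Lemma \ref{cov} and \eqref{claim} bound the integrand by $O(K^3M/(L|y-y'|))$. For all $y,y'$ the integrand is $O(K^{O(1)}M)$, by the Cauchy--Schwarz inequality, Theorem \ref{upper} and the case $y'=y$ of \eqref{claim}. Therefore
\begin{equation}\label{second}
\la|\Gamma|^2\ra\ll K^{O(1)}\ell_ae^{-\ell_a}M .
\end{equation}
By \eqref{first} and \eqref{second}, the square of \eqref{cs} is
$$\ll N^2\exp\big(-2\ell_a^{1/3}+O(\ell_a^{1/4})\big)=o(\cN^2).$$

Average over the intervals $I'$, sum over $a$ and add \eqref{bad}. The left side of \eqref{step} is then at most $(O(2^{-J})+o(1))\cN$. As $J$ is arbitrary, this proves \eqref{step}, and with it Theorem \ref{main}.

\section{The inequality}\label{ineq}

It remains to prove Theorem \ref{upper}. The argument is Harper's \cite{H1}, with the factor $F$ carried along.

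Let $\kappa$ be a constant, large in terms of $m$ and the bounds on the shifts. For $2\le z\le T^{1/\kappa}$, $t\asymp T$ and a shift $v$,
\begin{multline}\label{sound}
\log|Z(t+v)|\le\Re\sum_{p\le z}\frac{w_z(p)}{p^{1/2+i(t+\Re v)}}\\
+\frac12\Re\sum_{p\le\min(\sqrt z,L)}\frac1{p^{1+2i(t+\Re v)}}+\frac L{\log z}+O(1),
\end{multline}
where
$$w_z(p)=p^{-1/\log z}\,\frac{\log(z/p)}{\log z}\in[0,1].$$
For real $v$ this is \cite[Proposition 1]{H1}, a form of the inequality of \cite{S}. Its proof bounds $\log|\zeta(\frac12+\frac1{\log z}+i(t+\Re v))|$ by the right side with $L/(2\log z)$ in place of $L/\log z$. The modulus of the completed zeta-function increases with horizontal distance from the critical line. Together with Stirling's formula, this gives \eqref{sound} for every shift $v$.

Put $z_j=x^{e^j}$ and $\kappa_j=L/\log z_j$ for $0\le j\le n$, where $n$ is the largest integer with $\kappa_n\ge\kappa$. For $1\le j\le l\le n$ let
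$$Y_{j,l}=\Re\sum_{z_{j-1}<p\le z_j}\frac{w_{z_l}(p)d_pX_p}{\sqrt p}.$$
Sum \eqref{sound} over the shifts $v_1,\dots,v_m$ with $z=z_l$. For every $0\le l\le n$ we get
$$|Z(v)|\ll\exp\Big(\Sigma_l+\sum_{j\le l}Y_{j,l}+m\kappa_l\Big),$$
evaluated at $X_p=p^{-it}$. Here $\Sigma_l$ is a real linear form with leading coefficients $w_{z_l}(p)d_p\approx d_p$.

By \eqref{diag} and Hoeffding's inequality, applied to moments of order about $\lambda^2$, the set of $t$ with $|\Sigma_l|>\lambda^2$ for some $l$ has negligible relative measure. Since $Z(v)$ and $F^\sharp$ are moderate, we may discard it. For the remaining $t$ we have $e^{\Sigma_l}\ll|(e^{\Sigma_l/2})^\sharp|^2$, the approximation being the Taylor polynomial of Lemma \ref{short}.

Given $t$, let $l\le n$ be the largest integer such that $|Y_{j,l'}|\le\kappa_j^{3/4}$ whenever $1\le j\le l$ and $j\le l'\le n$. Put $\Theta_n=1$, and for $l<n$ put
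$$\Theta_l=\sum_{l'>l}\big(Y_{l+1,l'}/\kappa_{l+1}^{3/4}\big)^{2\lfloor\kappa_{l+1}/10\rfloor}.$$
For the chosen $l$ we have $\Theta_l\ge1$. Let $e_j$ be the Taylor polynomial of the exponential of degree $h_j=\lceil10\kappa_j^{3/4}\rceil$. If $|Y|\le\kappa_j^{3/4}$, then $e^Y=(1+O(e^{-h_j}))e_j(Y/2)^2$. Hence, apart from the discarded set,
\begin{equation}\label{maj}
|Z(v)|\,|F^\sharp|^2\ll\sum_{l=0}^ne^{m\kappa_l}\,\big|(e^{\Sigma_l/2})^\sharp F^\sharp\big|^2\,\Theta_l\prod_{j\le l}e_j(Y_{j,l}/2)^2 .
\end{equation}

The right side is a nonnegative polynomial. Its length is at most $T^{1/2}$, since $\Theta_l$ has length at most $T^{1/5}$ and $\sum_j2h_j/\kappa_j\ll\kappa^{-1/4}$. By \eqref{diag} we may replace its average by its expectation. This factorises, because the ranges of primes are disjoint.

The primes up to $x$ give $\E[e^{\Sigma_l}|F|^2]$ plus a negligible amount. Each $Y_{j,l}$ is sub-Gaussian with parameter $O_m(1)$. So, for $\kappa$ large, $\|e_j(Y_{j,l}/2)-e^{Y_{j,l}/2}\|_2\le e^{-h_j}$. Since $\E\exp(\Re(cX_p))\le\exp(|c|^2/4)$, it follows that
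$$\prod_{j\le l}\E\,e_j(Y_{j,l}/2)^2\ll\prod_{j\le l}\E\,e^{Y_{j,l}}\le\exp\Big(\sum_{x<p\le T}\frac{|d_p|^2}{4p}\Big).$$
Finally, $\kappa_l=e\kappa_{l+1}$ and $n-l\le\log\kappa_l$. So for $l<n$ and $\kappa$ large,
$$e^{m\kappa_l}\,\E\Theta_l\le e^{m\kappa_l}(n-l)\big(O_m(\kappa_{l+1}^{-1/2})\big)^{\lfloor\kappa_{l+1}/10\rfloor}\le e^{-\kappa_{l+1}}.$$
Also $e^{m\kappa_n}\ll1$. Thus $\sum_le^{m\kappa_l}\E\Theta_l\ll1$, and \eqref{maj} gives Theorem \ref{upper} with $S$ running over $\Sigma_0,\dots,\Sigma_n$.

\end{document}
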